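\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\ps}{pos}
\DeclareMathOperator{\ngt}{neg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Flips in corank four]{Flips in corank four and the projectivization of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flip graph of a vector configuration has the triangulations of the
configuration as vertices and the bistellar flips as edges. Azaola and
Santos proved that it is connected in corank three and left corank four
open. We prove that it is connected for every configuration of corank
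four, with no hypothesis of general position, and that its diameter is
polynomially bounded for point configurations. We deduce the conjecture
of Fujino and Sato for Picard number at most four: every complete
$\mathbb Q$-factorial toric variety of such Picard number becomes
projective after finitely many flips, flops and anti-flips. We end with
counterexamples for every larger Picard number.
\end{abstract}

\maketitle

\section{Introduction}

Fix a real matrix $A$ with $d$ independent rows and with columns
$a_1,\ldots,a_n$, which may be zero or repeated. Its {\em corank} is
$n-d$. A {\em triangulation} of $A$ is a simplicial complex $T$ of subsets
of $\{1,\ldots,n\}$ such that each $y\in\cone(A)$ equals $Ax$ for exactly
one $x\geq 0$ whose support is a face of $T$. If the columns lie in an
open half-space we call $A$ a {\em point configuration}, and we recover
the usual triangulations of $n$ points in $\R^{d-1}$. If the columns are
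rational and $\cone(A)=\R^d$, a triangulation is the fan of a complete
$\mathbb Q$-factorial toric variety. The {\em flip graph} of $A$ joins two
triangulations when they differ by a bistellar flip.

The regular triangulations span a connected subgraph \cite{GKZ},
\cite{DRS}, and in corank at most two there are no others \cite{Lee},
\cite{DRS}. Azaola and Santos \cite{AS} proved that the flip graph is
connected in corank three, and left the case of corank four open. Santos
\cite{San00}, \cite{San05} then found disconnected flip graphs, including
one of corank ten \cite{San06}. In corank four, Khoury \cite{Khoury} has
recently proved connectivity for eight points in general position in
$\R^3$.

The same question arises in birational geometry. Fujino and Sato
\cite[Conjecture 1.4]{FS1} conjectured that every complete
$\mathbb Q$-factorial toric variety can be made projective by finitely
many flips, flops and anti-flips. They have since proved this for
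threefolds \cite{FS2} and disproved it in every dimension at least five
\cite{FS3}, \cite{FS4}. Here the corank is the Picard number, and the rays
of the fans of interest are rarely in general position.

In Section 2 we attach to a triangulation a nonconvex cone of linear
dependencies whose extreme rays give its flips. In corank four this cone
can be sliced into planar sets, and Section 3 measures how such sets wind
around each other. In Section 4 a maximum principle for the winding angle
answers the question of Azaola and Santos.

\vspace{.1in}

\noindent{\bf Theorem 4.1.} The flip graph of every matrix of corank four
is connected. For a point configuration its diameter is $O(n^8)$.

\vspace{.1in}

In Section 5 we show that the flips can be chosen so that no vertex is
lost. This gives the conjecture of Fujino and Sato for small Picard
number, in every dimension.

\vspace{.1in}

\noindent{\bf Theorem 5.1.} Every complete $\mathbb Q$-factorial toric
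variety of Picard number at most four can be made projective by finitely
many flips, flops and anti-flips.

\vspace{.1in}

Section 6 shows that the number four is optimal in both theorems.

\vspace{.1in}

\noindent{\bf Theorem 6.1.} For each $\rho\geq 5$ there is a complete
$\mathbb Q$-factorial toric variety of Picard number $\rho$ and dimension
$\rho+20$ that cannot be made projective by flips, flops and anti-flips.

\section{The Dependency Cone of a Triangulation}

This section describes flips in terms of $L=\ker(A)$, in any corank. For
$u\in L$ write $u=u^+-u^-$, where $u^+,u^-\geq 0$ have disjoint supports
$\ps(u)$ and $\ngt(u)$. A {\em circuit} is a nonzero element of $L$ of
minimal support. For a triangulation $T$ we denote by $s_T(y)$ the unique
representation of $y$ supported on a face. The map $s_T$ is continuous.

\begin{definition}
The {\em dependency cone} of $T$ is
$$X(T)=\{u\in L\setminus\{0\} : \ngt(u)\in T\}.$$
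A vector $u$ of a cone $X\subseteq L\setminus\{0\}$ is {\em extreme} if
there is no $v\in L\setminus\R u$ with $u+sv\in X$ for all small $|s|$.
\end{definition}

The set $X(T)$ is a finite union of closed polyhedral cones with the
origin removed. These are the duals of the cones in the virtual chamber
of $T$, in the sense of \cite{DHSS}. Uniqueness of representations gives
$X(T)\cap-X(T)=\emptyset$. The triangulation is regular exactly when some
linear form is positive on $X(T)$. In that case every nonempty closed
subcone of $X(T)$ has an extreme vector.

Let $u$ be a circuit with $P=\ps(u)$, $N=\ngt(u)$ and zero set $F$. Suppose
that $N\in T$, and that for some complex $\Delta$ on $F$ the faces of $T$
containing $N$ are exactly the sets
\begin{equation}\label{star}
N\cup P'\cup\delta,\qquad P'\subsetneq P,\quad\delta\in\Delta.
\end{equation}
If $N\neq\emptyset$, the {\em flip at $u$} deletes these faces and adds the
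faces $P\cup N'\cup\delta$ with $N'\subsetneq N$ and $\delta\in\Delta$. The
two triangulations refine the {\em subdivision of the flip}, whose maximal
cells are their common maximal simplices and the maximal sets
$P\cup N\cup\delta$.

\begin{lemma}\label{extreme}
An extreme vector $u$ of $X(T)$ is a circuit satisfying \eqref{star}.
Hence $T$ has a flip at $u$ unless $u\geq 0$.
\end{lemma}

\begin{proof}
If $v\in L$ is supported in $\supp(u)$ then $u+sv\in X(T)$ for small $|s|$.
So $u$ is a circuit. Also $P\notin T$, since $-u\notin X(T)$. Put
$\Delta=\{\delta\subseteq F:N\cup\delta\in T\}$. Every face containing $N$
then has the form \eqref{star}.

Conversely, let $\sigma$ have this form, and choose $x\geq 0$ close to
$u^-$ with support $\sigma$. Then $x'=s_T(Ax)$ is close to $u^-$, so its
support contains $N$. For $v=x'-x$, both $\ps(v)\cap F$ and $\ngt(v)\cap F$
lie in $\Delta$. Thus $u+sv\in X(T)$ for small $|s|$, and so $v\in\R u$.
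Each of $x$ and $x'$ vanishes somewhere on $P$, which forces $v=0$. Hence
$\sigma\in T$.
\end{proof}

\begin{lemma}\label{change}
Let $T'$ be obtained from $T$ by a flip at $u$, and write $X=X(T)$ and
$X'=X(T')$.
\begin{enumerate}
\item[(a)] The vectors of $X\setminus X'$ are those of $X$ that are
negative on $N$. The vectors of $X'\setminus X$ are those of $X'$ that are
negative on $P$.
\item[(b)] If $y\in X'\setminus X$, then $y-su\in X'\setminus X$ for all
$s\geq 0$, and $u+sy\in X$ for small $s>0$.
\item[(c)] If $y\notin\R u$ and $u+sy\in X$ for small $s>0$, then
$\kappa u-y\notin X$ for all $\kappa\in\R$. In particular $u$ is extreme
in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are read off from the definition of a flip. The
hypothesis of (c) says that $\delta=\ngt(y)\cap F$ lies in $\Delta$. This is
unchanged by adding multiples of $u$ to $y$, so we may take $\kappa=0$.
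Let $\mu\geq 0$ be maximal with $x=y^--\mu u\geq 0$. The support of $x$ lies
in a set of the form \eqref{star}, and $Ax=Ay^+$. If $-y\in X$ then
$x=y^+$, which gives $y=-\mu u$, a contradiction.
\end{proof}

The next lemma is the topological input for Theorem \ref{main}.

\begin{lemma}\label{homology}
Suppose that the columns other than $a_i$ are linearly dependent. Put
$Y=X(T)\cap\{u_i\geq 0\}$ and $Z=X(T)\cap\{u_i=0\}$. Then
$H_*(Y,Z;\mathbb Z)=0$.
\end{lemma}

\begin{proof}
The set $E=\{x\geq 0:\supp(x)\notin T\}$ is convex. The map
$x\mapsto x-s_T(Ax)$ from $E$ to $X(T)$ has the continuous section
$u\mapsto u^+$, so $X(T)$ is contractible. The same maps exhibit
$X(T)\cap\{u_i\leq 0\}$ as a retract of the nonempty convex set
$E\cap\{x_i=0\}$. The lemma follows by excision.
\end{proof}

We also use regular refinements \cite[Section 2.3]{DRS}. Let $S$ be a
polyhedral subdivision of $A$, and let $w\in\R^n$ be positive on every
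nonzero nonnegative dependency supported in a cell. Replacing each cell by
its regular subdivision with heights $w$ gives a subdivision $S_w$. When
$S_w$ is a triangulation, a subset $G$ of a cell is a face exactly if
$w\cdot u>0$ for each nonzero $u\in L$ supported in that cell with
$\ngt(u)\subseteq G$. For the trivial subdivision of a point configuration
the following is due to Pournin and Liebling \cite{PL}.

\begin{lemma}\label{refine}
Two triangulations $S_w$ and $S_{w'}$ are joined by a path of flips that
preserves their common faces and uses each circuit at most once.
\end{lemma}

\begin{proof}
Perturb $w$ and $w'$ so that the segment between them crosses the
hyperplanes orthogonal to circuits one at a time. At a crossing the cells
of the refinement contain at most one circuit, up to scaling, so the
triangulation is unchanged or changes by a flip
\cite[Section 1.2]{San06}. The condition for $G$ to be a face is convex in
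the heights.
\end{proof}

\section{Winding Angles in the Plane}

This section contains the planar facts that we need. A {\em polyhedral
set} is a finite union of closed convex polyhedra in $\C$. A point of such
a set is {\em extreme} if it is not the midpoint of a segment in the set.
A ray is {\em upward} or {\em downward} if its direction has positive or
negative imaginary part.

\begin{definition}
A pair $(R,B)$ of disjoint polyhedral sets, called red and blue, is
{\em admissible} if all their connected components are unbounded, every ray
in $R$ is upward, and every ray in $B$ is downward. It is an
{\em extension} of an admissible pair $(R_0,B_0)$ if $R_0\subseteq R$,
$B_0\subseteq B$, and the extreme points of $R$ and $B$ lie in $R_0$ and
$B_0$ respectively.
\end{definition}

A {\em red tail} is a polygonal path ending in an upward ray, and a
{\em blue tail} is one ending in a downward ray. For a red tail $\alpha$ and
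$x\notin\alpha$, take the continuous branch of $\arg(\alpha(s)-x)$ that lies
in $(0,\pi)$ for large $s$, and let $\theta(\alpha,x)$ be its initial value.
For a blue tail $\beta$ define $\theta(x,\beta)$ in the same way from
$\arg(x-\beta(s))$. Both are continuous in $x$ off the tail.

Let $(R,B)$ be admissible, and let $\alpha\subseteq R$ and
$\beta\subseteq B$ be tails starting at $r$ and $b$. The function
$\alpha(s)-\beta(s')$ has no zero on $[0,\infty)^2$, and it has positive
imaginary part outside a compact set. Hence
$\theta(\alpha,b)=\theta(r,\beta)$. This number depends on neither tail, and
we denote it by $\theta(r,b)$. It is a continuous branch of $\arg(r-b)$ on
$R\times B$, and it lies in $(0,\pi)$ outside a compact set. Put
$$t^+=\max(\pi,\sup\theta),\qquad t^-=\min(0,\inf\theta).$$
If $\theta(r,b)=t^+>\pi$ we call the segment $[r,b]$ {\em critical}.
Replacing $(R,B)$ by $(-B,-R)$ exchanges the colors and preserves $\theta$.
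The reflection $x\mapsto-\bar x$ replaces $\theta$ by $\pi-\theta$.

\begin{lemma}\label{level}
The ends of an inclusion-maximal critical segment are extreme points. An
extension of $(R_0,B_0)$ has the same $t^+$ and $t^-$ as $(R_0,B_0)$, and
each of its critical segments lies in a critical segment of $(R_0,B_0)$.
\end{lemma}

\begin{proof}
If an end of a critical segment is not extreme, it can be moved so as to
increase $\theta$ or to lengthen the segment along its line. This proves
the first claim. By compactness each critical segment of an extension lies
in a maximal one, whose ends are then in $R_0$ and $B_0$. The claim for
$t^-$ follows by reflection.
\end{proof}

For the rest of the section fix an admissible pair $(R_0,B_0)$ with
$t=t^+>\pi$. Every horizontal line meets $R_0\cup B_0$, since otherwise
$R_0$ would lie above it, $B_0$ below it, and $\theta$ in $(0,\pi)$.

Let $\hat R$ be the closure of the union of the red sets of all extensions,
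and define $\hat B$ likewise. Every point with sufficiently negative
imaginary part lies in $\hat B$, because we may add a downward ray starting
at a low point of $B_0$. Similarly every high point lies in $\hat R$. For
$r\in R_0$ and $x\in\hat B\setminus R_0$ put $\theta(r,x)=\theta(\alpha,x)$,
where $\alpha\subseteq R_0$ is a tail from $r$. By continuity and Lemma
\ref{level}, this is independent of $\alpha$ and is at most $t$. In the same
way we define $\theta(x,b)\leq t$ for $x\in\hat R\setminus B_0$ and
$b\in B_0$.

\begin{lemma}\label{fill}
Let $(R,B)$ be an extension, and let $\Omega$ be a polyhedral set whose rays
are upward, with $\Omega\cap\hat B\subseteq R_0$. Then there is an extension
$(R',B)$ with $R\cup\Omega\subseteq R'$. The same holds with the colors
exchanged.
\end{lemma}

\begin{proof}
We first add to $R$ a generic point $x\notin R\cup\hat B$. Color a ray from
$x$ by the first of $R$ and $B$ that it meets. If it meets neither, color
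it red when upward and blue when downward. The color is locally constant in
the direction, except at rays through a vertex of a convex piece of $R$ or
$B$, and at horizontal rays that meet nothing. Since $x$ is generic and
every horizontal line meets $R\cup B$, two opposite rays are never both
exceptional. If opposite nonexceptional rays always had different colors,
the coloring would extend to an odd locally constant function on the
circle, which is impossible. So some two opposite rays have the same color.
The part of their line between the first hits is a segment or a ray, and
adding it to that color gives an extension. As $x\notin\hat B$, the color is
red.

Now write $\Omega$ as a union of convex polyhedra, each of which has a
vertex. Surround each vertex that is not in $R_0$ by a small triangle
disjoint from $\hat B$, choosing its corners one at a time and adding them
to the red set as above. Then add the triangles and $\Omega$. The resulting
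set misses $B$, has no bounded component, and has no extreme point outside
$R_0$.
\end{proof}

\begin{lemma}\label{three}
In an extension let $\alpha$ be a red tail from $r$ and $\beta$ a blue tail
from $b'$. If $b\notin\alpha\cup\beta$ and
$\theta(\alpha,b)=\theta(b,\beta)=t$, then $[r,b']$ is a critical segment
with $b$ in its interior.
\end{lemma}

\begin{proof}
The points $r,b,b'$ lie on a line in this order, and we direct the line
accordingly. Call $x\in(r,b]$ {\em good} if a small disc about $x$ has the
following properties. Its open right half misses $\alpha$, and
$\theta(\alpha,\cdot)$ is close to $t$ there. Its open left half misses
$\beta$, and $\theta(\cdot,\beta)$ is close to $t$ there. The good points
form an open set containing $b$.

Let $x\in(r,b]$ be a limit of good points. If $x\notin\alpha$, then
$\theta(\alpha,x)=t$, and $\theta(\alpha,\cdot)>t$ on the left half-disc.
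This half-disc therefore misses $\beta$. On it $\theta(\cdot,\beta)$ is a
continuous branch of $\arg(\cdot-b')$, and so is close to $t$. Thus $x$ is
good. If $x\notin\beta$ we argue in the same way, using that
$\theta(\cdot,\beta)>t$ on the right half-disc. So all of $(r,b]$ is good.
Letting $x$ tend to $r$ gives $\theta(r,\beta)=t$.
\end{proof}

\section{Connectivity in Corank Four}

We now prove our main result.

\begin{theorem}\label{main}
The flip graph of every matrix of corank four is connected. For a point
configuration its diameter is $O(n^8)$.
\end{theorem}

There are $O(n^3)$ circuits up to scaling, so by Lemma \ref{refine} it is
enough to join each triangulation to a regular one. As in \cite{AS}, we use
flips that change the star of one element monotonically. In corank four
these can get stuck, and the winding angle measures progress when they do.
Call $T$ {\em split} if $X(T)$ has an extreme vector $u\geq 0$. This never
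happens for a point configuration.

\begin{lemma}\label{split}
A split triangulation of corank four is joined by flips to a regular one.
\end{lemma}

\begin{proof}
By Lemma \ref{extreme}, $T$ is the join $\partial P*\Delta$. The columns in
$P$ positively span a subspace, and $\Delta$ triangulates the other columns
modulo this subspace. That configuration has corank three, so by \cite{AS}
a path of flips joins $\Delta$ to a regular triangulation. For consecutive
$\Delta',\Delta''$ on the path, add $P$ to every cell of the subdivision of
the flip. Giving $P$ small positive heights exhibits $\partial P*\Delta'$
and $\partial P*\Delta''$ as regular refinements of the result, so Lemma
\ref{refine} joins them. Such heights also show that $\partial P*\Delta'$ is
regular when $\Delta'$ is.
\end{proof}

In the next three lemmas we work in a component of the flip graph with no
split triangulation, so that every extreme vector gives a flip. We also
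assume that there is a distinguished index $0$, and that $L$ has linear
coordinates $(h,u_0,z)\in\R\times\R\times\C$ with the following properties,
where $\lambda$ is the plane $\{h=u_0=0\}$.
\begin{enumerate}
\item[(G1)] If $u\in L\setminus\lambda$ has $u_0=0$, there is $v\in L$ with
$v_0=1$ and with $v_i=0$ for every $i\neq 0$ such that $u_i=0$.
\item[(G2)] Consider the lines cut out by the equations $u_i=0$ in the plane
$\{h=1,\,u_0=0\}\cong\C$. None of them is horizontal, and no two of their
intersection points have the same imaginary part.
\end{enumerate}
Call $T$ {\em upward} if $\im z>0$ on $X(T)\cap\lambda$. By (G2) it is
enough that $\im z\geq 0$ there. Put
$$R(T)=\{x:(1,0,x)\in X(T)\},\qquad B(T)=\{x:-(1,0,x)\in X(T)\}.$$
These are disjoint unions of closed cells of the line arrangement in (G2).
For upward $T$, the rays in $R(T)$ are upward and those in $B(T)$ are
downward. Call an upward $T$ {\em reduced} if $X(T)$ has no extreme vector
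with $u_0>0$.

\begin{lemma}\label{reduce}
From an upward $T$, at most $O(n^3)$ flips lead to a reduced $T'$ with
$X(T')\cap\{u_0\geq 0\}\subseteq X(T)$. If $T$ is reduced then $(R(T),B(T))$
is admissible. If moreover $t^+=\pi$ and $t^-=0$, then $T$ is regular.
\end{lemma}

\begin{proof}
Let $Y$ and $Z$ be as in Lemma \ref{homology}, with $i=0$. By Lemma
\ref{change}(a), a flip at a vector with $u_0>0$ removes that circuit from
$Y$ and adds nothing to $Y$. This proves the first claim.

Let $T$ be reduced. Suppose that $Y'$ is a union of components of $Y$, and
that a linear form $\ell$ is positive on $Y'\cap Z$. We claim that
$Y'\subseteq Z$. For large $K$ the form $\ell+Ku_0$ is positive on $Y'$, and
so defines a compact section of $Y'$. Take the set where $u_0$ is maximal
on this section. A vertex of its convex hull is extreme in $Y'$, so the
maximum is zero.

A bounded component of $R(T)$ or $B(T)$ gives a component $Z'$ of $Z$ on
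which $h$ has constant sign. By Lemma \ref{homology} the component of $Y$
containing $Z'$ meets $Z$ only in $Z'$. By the claim it equals $Z'$, which
contradicts (G1). So the pair is admissible.

If $t^+=\pi$ and $t^-=0$, then $\im r\geq\im b$ for all $r\in R(T)$ and
$b\in B(T)$, and by (G2) a horizontal line strictly separates the two sets.
Thus some $\ell=\im z-ch$ is positive on $Z$. By the claim $Y=Z$, and so
$\ell-Ku_0$ is positive on $X(T)$ for large $K$.
\end{proof}

Now let $T_0$ be reduced, put $(R_0,B_0)=(R(T_0),B(T_0))$, and suppose that
$t=t^+>\pi$. Fix a critical segment $[r,b]$ of greatest length. Call an
upward $T$ {\em acceptable} if
$$R(T)\cap\hat B\subseteq R_0\quad\text{and}\quad
B(T)\cap\hat R\subseteq B_0.$$
By Lemma \ref{fill}, $R(T)$ and $B(T)$ then lie in an extension of
$(R_0,B_0)$. The next lemma is the heart of the proof. Its third step is a
polyhedral relative of the classical maximum principle for the gradient of
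a saddle surface.

\begin{lemma}\label{key}
At most $O(n^3)$ flips lead from $T_0$ to an acceptable $T_1$ such that
$R_0\subseteq R(T_1)$, $B_0\subseteq B(T_1)$, and one of $(1,0,r)$ and
$-(1,0,b)$ is extreme in $X(T_1)$.
\end{lemma}

\begin{proof}
Starting from $T_0$, flip at vectors with $u_0<0$ for as long as this can be
done with an acceptable result. Each such flip adds a circuit to the part
of the dependency cone with $u_0\geq 0$ and removes nothing from that part.
So we stop after $O(n^3)$ flips at some $T_1$, and $X_1=X(T_1)$ contains
$Y=X(T_0)\cap\{u_0\geq 0\}$.

{\em Step 1: a blue cone.} Let $u$ be extreme in $X_1$ with $u_0<0$. The
flip at $u$ is not acceptable. Hence it creates a vector $y\notin X_1$ of
the form $(0,0,x)$ with $\im x<0$, or $(1,0,x)$ with $x\in\hat B$, or
$-(1,0,x)$ with $x\in\hat R$. By Lemma \ref{change}(b), $\cone(-u,y)$ misses
$X_1$, and $-u-sy\in-X_1$ for small $s>0$. Let $W\subseteq L\setminus\{0\}$
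be the closure of $(-X_1)\cap\{u_0>0\}$, together with one such cone for
each extreme ray. Then $Y$ and $W$ are disjoint, and neither has an extreme
vector with $u_0>0$.

For $0\leq\phi\leq\pi$ let $Y_\phi=\{x:(\cos\phi,\sin\phi,x)\in Y\}$, and
define $W_\phi$ likewise. We have
$$Y_0=R_0,\quad Y_\pi=-B_0,\quad W_0\subseteq\hat B,\quad
W_\pi\subseteq-\hat R.$$
Since $\im z$ is positive on $Y\cap\lambda$, the points of $Y_\phi$ of large
modulus are high, uniformly in $\phi$, and each starts an upward ray in
$Y_\phi$. Similarly the distant points of $W_\phi$ are low.

From any point of $W_\phi$ with $0<\phi<\pi$ there is a polygonal path in
$W$, along which $\phi$ weakly decreases, that reaches $W_0$ or goes to
infinity in a slice. Indeed, suppose that none goes to infinity. Inside a
polyhedral piece of $W$ we can then descend to one of finitely many
generating rays, so there is a least reachable value of $\phi$. The
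reachable points in that slice form a compact set, and a vertex of its
convex hull is extreme in $W$ unless $\phi=0$. The same holds for increasing
$\phi$, and for $Y$.

{\em Step 2: an angle.} A {\em strand} is a continuous map
$\gamma:[0,\pi]\to\C$ with $\gamma(\phi)\notin Y_\phi$ for all $\phi$, with
$\gamma(0)\in\hat B$, and with $\gamma(\pi)\in-\hat R$. Every point of every
$W_\phi$ lies on a strand. To see this, take the paths of Step 1, stop a
path going to infinity at a low point and continue it with constant $z$,
and slightly tilt the pieces on which $\phi$ is constant. A point of $W_0$
or $W_\pi$ is first joined by a segment to the part of $W$ with $u_0>0$.

Write $(h,u_0)=\varrho(\cos\phi,\sin\phi)$. For a strand $\gamma$, the
function $z-\varrho\gamma(\phi)$ is continuous and nonzero on $Y$. On
$Z=Y\cap\{u_0=0\}$ it has a continuous argument, given by
$\theta(\cdot,\gamma(0))$ on $R_0$, by $\theta(-\gamma(\pi),\cdot)$ on $B_0$,
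and by the value in $(0,\pi)$ on $\lambda$. By Lemma \ref{homology} we have
$H^0(Y,Z)=H^1(Y,Z)=0$, so this extends uniquely to a continuous argument
$\Theta_\gamma$ on $Y$.

The descending paths in $Y$ show that the values of $\Theta_\gamma$ on
$Y_\phi$ depend only on the restriction of $\gamma$ to $[0,\phi]$. The
ascending paths show that they depend only on its restriction to
$[\phi,\pi]$. By splicing two strands we see that they depend only on
$\gamma(\phi)$. We thus get a branch $\Theta$ of $\arg(x-x')$ on
$$M=\{(\phi,x,x'):x\in Y_\phi,\ x'\in W_\phi\}.$$
It is continuous, because nearby points of $W$ lie on uniformly close
strands. It is at most $t$ when $\phi$ is $0$ or $\pi$. It lies in $(0,\pi)$
if $|x'|$ is large, as a constant strand shows, and also if $|x|$ is large,
as an upward ray from $x$ shows. So the set $\{\Theta\geq t\}$ is compact.

{\em Step 3: $\Theta<t$ whenever $0<\phi<\pi$.} Otherwise $\Theta$ attains
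its maximum at a point with $0<\phi<\pi$. Among such points minimize $|D|$,
where $D=(x-x')/\sin\phi$, and then maximize $\phi$. This is possible
because $|D|$ tends to infinity as $\phi$ tends to $0$ or $\pi$. The two
corresponding vectors are interior to segments of $Y$ and $W$ transverse to
their rays. If one of these segments stays in the slice, move only that
vector. If neither does, move both, keeping them in a common slice; then
$D$ is an affine function of $\cot\phi$. If $D$ varies, it moves in both
directions along a line, so we can increase its argument, or keep the
argument and decrease $|D|$. If $D$ is constant, we can increase $\phi$.
Each case is a contradiction.

{\em Step 4.} Suppose that neither $f=(1,0,r)$ nor $g=-(1,0,b)$ is extreme
in $X_1$. Let $v$ be given by (G1) for $f$. After adding a multiple of $f$
we have $v=(0,1,\xi)$, and $f+sv\in Y$ for small $s>0$. Choose a segment of
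$X_1$ through $f$ with direction $k+\kappa v\notin\R f$, where $k_0=0$. For
small $|s|$ we have $\ngt(f+sk)\subseteq\ngt(f+sk+s\kappa v)$, and so
$f+sk\in X_1$. By Lemma \ref{level} the point $r$ is extreme in $R(T_1)$,
and therefore $k\in\R f$. It follows that $f-sv\in X_1$, so that
$-f+sv\in W$ for small $s>0$. In the same way there is $v'=(0,1,\xi')$ with
$g+sv'\in Y$ and $-g+sv'\in W$.

After scaling, the pairs $(f+sv,-g+sv')$ and $(g+sv',-f+sv)$ are points of
$M$ with $0<\phi<\pi$. On both of them $\Theta$ tends to $\theta(r,b)=t$ as
$s\to 0$. Their differences $x-x'$ are positive multiples of
$r-b+s(\xi-\xi')$ and $r-b-s(\xi-\xi')$. So $\Theta\geq t$ on one of them,
contradicting Step 3.
\end{proof}

\begin{lemma}\label{progress}
At most $O(n^3)$ flips lead from $T_0$ to a reduced $T_3$ with
$t^+(T_3)\leq t$ and $t^-(T_3)\geq t^-(T_0)$. If $t^+(T_3)=t$, then each
critical segment of $T_3$ lies in one of $T_0$, and none contains $[r,b]$.
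\end{lemma}

\begin{proof}
Take $T_1$ from Lemma \ref{key}. Changing the sign of $h$ exchanges the
colors, so we may assume that $u=-(1,0,b)$ is extreme in $X_1$. Flip at $u$
to get $T_2$, and put $X_2=X(T_2)$.

Let $C$ be the set of nonzero $c\in\C$ with $b-sc\in B(T_1)$ for small
$s>0$. For $c\in C$ the ray $b-\R_{\geq 0}c$ misses $r$, by Lemma
\ref{change}(c). It does not prolong $[r,b]$ either, by Lemma \ref{level}.
Since $\theta(r,b-sc)\leq t$ for small $s$, the argument of $r-(b+sc)$ is
strictly increasing in $s$. Hence for $s>0$,
\begin{equation}\label{notblue}
[b,b+sc]\cap R_0=\emptyset\quad\text{implies}\quad b+sc\notin\hat B.
\end{equation}

Write a vector of $X_2\setminus X_1$ outside $\R u$ as $\kappa u+(0,0,c)$.
Lemma \ref{change}(b) shows that $c\in C$ and gives two cases. If
$\kappa<0$, the vector represents a red point $b+sc$ with $[b,b+sc]$
disjoint from $R_0$. If $\kappa\geq 0$, then $(0,0,c)\in X_2$ and the whole
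ray $b+\R_{\geq 0}c$ misses $R_0$. All low points lie in $\hat B$, so in the
second case \eqref{notblue} gives $\im c\geq 0$. Thus $T_2$ is upward, and
with $C'=\{c\in C:(0,0,c)\in X_2\}$ we have
$$R(T_2)\cap\hat B\subseteq R_0\cup\{b\},\qquad
B(T_2)\subseteq B(T_1)\cup(b-C').$$
The pair $(R_0,B_0\cup(b-C'))$ is an extension, since $b-C'$ misses $R_0$ by
Lemma \ref{change}(c). Apply Lemma \ref{fill} to it twice. For each small
open square $U$ about $b$, we obtain an extension containing
$(R(T_2)\setminus U,B(T_2))$.

Reduce $T_2$ to $T_3$ by Lemma \ref{reduce}. Let $r'\in R(T_3)$ and
$b'\in B(T_3)$, and compute $\theta(r',b')$ with a blue tail in $B(T_3)$. If
$r'\neq b$, this is the value of $\theta$ in one of these extensions, and
Lemma \ref{level} applies. If $r'=b$, the bounds
$t^-(T_0)\leq\theta\leq t$ follow by continuity, as $R(T_3)$ has no isolated
point. Moreover $\theta(b,b')\neq t$, for otherwise Lemma \ref{three} would
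give a critical segment longer than $[r,b]$. Finally, a critical segment at
level $t$ containing $[r,b]$ would equal $[r,b]$ and have $b$ as its blue
end. But $b\notin B(T_2)$.
\end{proof}

Two more lemmas bring an arbitrary triangulation into this setting. The
link of a vertex $i$ of $T$ is a triangulation of the other columns modulo
$a_i$, and their space of dependencies is identified with $L$.

\begin{lemma}\label{line}
Suppose that the dependency cone of the link of a vertex of $T$ has an
extreme vector. After relabeling, $T$ has a maximal simplex with complement
$\{1,2,3,4\}$ such that on $\lambda=\{u_1=u_2=0\}$ at most one coordinate
has the form $\alpha u_3+\beta u_4$ with $\alpha,\beta>0$. For any
triangulation with such a simplex, $X\cap\lambda$ lies in an open
half-plane.
\end{lemma}

\begin{proof}
Let $g$ be the extreme vector, with $P,N,F,\Delta$ taken in the link. Choose
a maximal $\delta\in\Delta$, and write $F\setminus\delta=\{1,2,3\}$. Take
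$v\in\lambda$ with $v_3=1$, and give the label $4$ to an index $j\in P$
maximizing $v_j/g_j$. By \eqref{star} the complement of $\{1,2,3,4\}$ is a
face. If an index $j$ of the link had $u_j=\alpha u_3+\beta u_4$ on
$\lambda$ with $\alpha,\beta>0$, then $j\in P$ and $v_j/g_j>v_4/g_4$. So only
the given vertex can have this property.

For the last claim use $(u_3,u_4)$ as coordinates on $\lambda$. The cone $X$
contains the nonzero vectors of the nonnegative quadrant, so it misses the
nonpositive quadrant. Suppose that $(-s,1)\in X$ with $s>0$, and increase
$s$. Since $(-1,0)\notin X$, some coordinate must become negative. Only the
exceptional coordinate can do so, and hence $(-\beta,\alpha)\in X$.
Similarly $(1,-s)\in X$ implies $(\beta,-\alpha)\in X$. These cannot both
hold. So the closed set $X\cap\lambda$ also misses one of the two remaining
open quadrants, and lies in an open half-plane.
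\end{proof}

\begin{lemma}\label{move}
Let $T$ be a triangulation of $A$ and let $i\neq j$. For small
$\epsilon>0$, the matrix $A'$ obtained by replacing $a_j$ with
$a^*=a_j-\epsilon a_i$ has a triangulation containing $T$.
\end{lemma}

\begin{proof}
Adjoin $a^*$ to $A$, and extend $T$ by coning over the boundary faces
visible from $a^*$, if any. The sum of the positively oriented maximal
simplices is a chain whose boundary is supported on facets of
$Q=\cone(A,a^*)$. Since $a_j=a^*+\epsilon a_i$, we have $Q=\cone(A')$, and
each facet containing $a_j$ contains $a^*$.

Replace $a_j$ by $a^*$ throughout the chain. The simplices containing both
disappear, the other new simplices are unchanged, and those of $T$ keep
their orientation. The boundary is still supported on facets of $Q$. So all
generic points of $Q$ are covered equally often, and a point deep inside a
simplex of $T$ is covered once. Consequently each interior facet of one of
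our simplices lies in exactly one other, on its opposite side. These two
properties characterize triangulations \cite[Section 4.5]{DRS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $d$, the case $d=0$ being trivial. By induction the link
of a vertex of $T$ is regular or has a flip. Either way its dependency cone
has an extreme vector, and we label the columns as in Lemma \ref{line}.

Add a row and a column $a_0=(0,\ldots,0,1)$, and cone $T$ with the vertex
$0$. Apply Lemma \ref{move} twice, replacing $a_1$ by $a_1-\epsilon_1a_0$
and $a_2$ by $a_2-\epsilon_2a_0$. We get a triangulation $\hat T$ of a
matrix $\hat A$ in which the link of $0$ is $T$. The kernel of $\hat A$ is
$L$, with the extra coordinate $u_0=\epsilon_1u_1+\epsilon_2u_2$. Choose
$\epsilon_2$ generically, so that $u_0$ lies in the span of a set of other
coordinates only if $u_1$ and $u_2$ do. Then (G1) holds with $h=u_1$. By the
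last claim of Lemma \ref{line} we can choose $z$ so that $\hat T$ is upward,
and a small rotation of $z$ gives (G2).

We claim that $\hat T$ is joined to a regular triangulation. By Lemma
\ref{split} we may assume that its component has no split triangulation.
Reduce $\hat T$, and apply Lemma \ref{progress} for as long as $t^+>\pi$. No
triple $(t,r,b)$ occurs twice. The points $r$ and $b$ are among the $O(n^2)$
vertices of the line arrangement, and they determine $t$ modulo $2\pi$.
Also $t=O(n)$, since we can compute it with a simple tail along the lines,
and each line contributes at most $\pi$. So $t^+=\pi$ after $O(n^5)$ rounds.
Replace $z$ by $-\bar z$ and repeat. The bound on $t^-$ in Lemma
\ref{progress} preserves what has been gained, so we reach $t^+=\pi$ and
$t^-=0$. By Lemma \ref{reduce} this triangulation is regular. We have used
$O(n^8)$ flips.

The column $a_0$ is not in the cone of the others, so $0$ is a vertex of
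every triangulation of $\hat A$. By \eqref{star}, a flip changes the link of
$0$ by a flip if $0$ lies in $N$ or is a vertex of $\Delta$, and otherwise
leaves it unchanged. The link in a regular triangulation is regular, since
its dependency cone is smaller. So $T$ is joined to a regular triangulation.
If $A$ is a point configuration then so is $\hat A$, the split case does not
arise, and the bound holds.
\end{proof}

\section{Connection to Toric Varieties}

We now apply Theorem \ref{main} to the conjecture of Fujino and Sato. We
recall their terms \cite[Definition 2.2]{FS1}. Let $V\to V_0$ be a small
projective toric birational morphism of relative Picard number one, with
$V$ a $\mathbb Q$-factorial variety, and let $-D$ be relatively ample. The
map from $V$ to the small model over $V_0$ on which $D$ is relatively ample
is a {\em flip}, {\em flop} or {\em anti-flip}, according to the sign of
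$K_V$ on the contracted curves.

\begin{theorem}\label{toric}
Every complete $\mathbb Q$-factorial toric variety of Picard number at most
four can be made projective by finitely many flips, flops and anti-flips.
\end{theorem}

These maps preserve the rays of the fan, so we need paths of {\em full}
triangulations, in which every column is a vertex.

\begin{lemma}\label{full}
Let $A$ have corank at most four and nonzero columns spanning distinct rays.
Then any two full triangulations are joined by flips through full
triangulations.
\end{lemma}

\begin{proof}
By Lemma \ref{refine} it suffices to join a full triangulation to a regular
full one in this way. We use induction on the corank. Theorem \ref{main},
or the results quoted in the introduction for smaller corank, give a path
to a regular triangulation. If it stays full we are done. Otherwise its
first flip that loses a vertex has $N=\{j\}$. This flip goes from $U^j$ to
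$U$, where $U$ is a full triangulation of the other columns and $U^j$ is its
stellar subdivision at $a_j$.

By induction there is a path $U=U_0,\ldots,U_m$ of full triangulations of
the other columns, with $U_m$ regular. Then $U_m^j$ is regular. Take the
subdivision of the flip between $U_k$ and $U_{k+1}$, and add $j$ to each cell
whose cone contains $a_j$. Both $U_k^j$ and $U_{k+1}^j$ are regular
refinements of the result: orient the circuit with the heights, and put
$w_j$ just below the interpolated value. Lemma \ref{refine} joins them
through full triangulations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
The fan is a full triangulation of the matrix of ray generators. The corank
is the Picard number, and regular triangulations give projective varieties.
A bistellar flip between full triangulations has $|P|,|N|\geq 2$, so its
subdivision is a fan with the same rays. The two triangulations are regular
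refinements of this fan for opposite heights, and every wall that is
removed has the same linear relation. They therefore define a flip, flop or
anti-flip. Now apply Lemma \ref{full}.
\end{proof}

\begin{remark}
Fujino and Sato \cite[Question 1.5]{FS3} ask for the least Picard number of
a complete $\mathbb Q$-factorial toric variety with no elementary
contraction, and place it between $3$ and $318$. A projective toric variety
of positive dimension has such a contraction, so Theorem \ref{toric} raises
the lower bound to five. We do not know the exact value.
\end{remark}

\section{A Counterexample of Picard Number Five}

In this section we show that Theorem \ref{toric} is sharp. Following the
strategy of Santos \cite{San05}, we construct faces that no sequence of
flips can remove.

\begin{theorem}\label{five}
For each $\rho\geq 5$ there is a complete $\mathbb Q$-factorial toric variety
of Picard number $\rho$ and dimension $\rho+20$ that cannot be made
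projective by flips, flops and anti-flips.
\end{theorem}

Let $E=\{v\in\R^5:\sum v_k=0\}$, with coordinate forms $e_0,\ldots,e_4$
indexed modulo five. Let $m$ be a large integer and $D=m^2+m+1$. Put
$$p_k=e_{k+1}-me_k,\qquad q_k=(m+1)e_k+e_{k-1},\qquad r_k=mp_{k+2}-Dq_k.$$
Let $\Gamma$ be the union of the ten cones $C_k=\cone(e_k,p_k)$ and
$C'_k=\cone(q_k,r_k)$, with the origin removed. Using $\sum e_k=0$ we find
\begin{align*}
e_{k+1}&=me_k+p_k, & q_{k+1}&=De_k+(m+1)p_k,\\
mp_{k+2}&=Dq_k+r_k, & r_{k+2}&=(m+1)q_k+Dp_{k+2}.
\end{align*}
So each generator of each cone lies in the relative interior of another,
and $\Gamma$ has no extreme vector. Systems of arcs with this property on
the two-sphere are studied by Viglietta \cite{Viglietta}.

As $m\to\infty$ the cones tend to half-planes:
$$C_k\to\R e_k+\R_{\geq 0}e_{k+1},\qquad
C'_k\to\R e_k-\R_{\geq 0}e_{k+2}.$$
Two cones whose limits have no index in common span complementary planes.
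The index $0$ occurs for $C_0,C'_0,C_4$ and $C'_3$. The planes of $C_0$ and
$C'_0$ are complementary because $e_0,e_1,q_0,p_2$ are independent, and
those of $C_4$ and $C'_3$ because $e_4,e_0,q_3,p_0$ are independent. The
other four pairs of cones share the rays of $e_0,q_0,p_0$ and $r_0$. Hence
whenever two of the ten planes meet, they meet in a line, and the two cones
share a ray of that line.

For each cone $C$ choose a generic rational triangle $\tau(C)$ in the plane
$C^\perp\subset E$. We require that as $m\to\infty$ the vertices tend to
\begin{align*}
\tau(C_0)&:\ (0,0,-3,1,2),\ (0,0,3,-2,-1),\ (0,0,1,1,-2),\\
\tau(C'_0)&:\ (0,2,0,-3,1),\ (0,-1,0,3,-2),\ (0,-1,0,-1,2),
\end{align*}
and to the cyclic shifts of these for the other cones. Each triangle has the
origin in its relative interior. Let $\mathcal B$ be the set of all thirty
vertices. By genericity, the triangles are its only linearly dependent
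subsets with at most three elements. Put
$$\mathcal B(C)=\{x\in\mathcal B:f(x)\geq 0\text{ for all }f\in C\},\qquad
G(C)=\mathcal B\setminus\mathcal B(C).$$

\begin{lemma}\label{wedge}
For large $m$, each of the ten cones $C$ has the following properties.
\begin{enumerate}
\item[(a)] A form in the span of $C$ that is nonnegative on $\mathcal B(C)$
lies in $C$.
\item[(b)] For each vertex $x$ of $\tau(C)$, some $f\in\Gamma$ is negative on
$\mathcal B(C)\setminus\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A generator of $C$ lies in another cone, so it vanishes on the triangle of
that cone. The second generator of $C$ does not vanish on that triangle,
and so is positive at one of its vertices. This vertex is in
$\mathcal B(C)$. Doing this for both generators proves (a).

For (b) it suffices to treat $C_0$ and $C'_0$, and to check strict
inequalities in the limit. A point of $\mathcal B(C_0)\setminus\tau(C_0)$ has
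a limit with $v_0=0$ and $v_1>0$. The possibilities are
$$(0,2,0,-3,1),\ (0,3,-2,-1,0),\ (0,1,1,-2,0),\ (0,3,-2,0,-1).$$
The forms $e_4-3e_1$, $-3e_1-e_3$ and $e_2+2e_3$ lie in the limits of $C'_4$,
$C'_1$ and $C_2$. Each is negative on these four points, and the $i$th form
is negative on the vertices of $\tau(C_0)$ other than the $i$th.

A point of $\mathcal B(C'_0)\setminus\tau(C'_0)$ has a limit with $v_0=0$ and
$v_2<0$. The possibilities are
$$(0,0,-3,1,2),\ (0,3,-2,-1,0),\ (0,3,-2,0,-1).$$
Here we use $e_1+3e_2$, $3e_2+e_3$ and $-2e_1-e_3$, which lie in the limits of
$C_1$, $C_2$ and $C'_1$.
\end{proof}

Let $L\subset\R^{\mathcal B}$ be the space of affine functions on $E$,
evaluated on $\mathcal B$, and let $A$ be a rational $25\times 30$ matrix with
kernel $L$. Since $L$ contains a positive vector, $\cone(A)=\R^{25}$.

\begin{lemma}\label{exists}
Some triangulation of $A$ has all ten sets $G(C)$ as faces.
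\end{lemma}

\begin{proof}
Take the regular subdivision defined by the form $u\mapsto u(0)$ on $L$. By
Gale duality \cite[Chapter 5]{DRS}, its maximal cells are the sets
$\mathcal B\setminus c$, where $c$ is a minimal subset with the origin in its
convex hull. The dependencies supported in such a cell form the space $L_c$
of linear forms vanishing on $c$. This is the span of $C$ if $c=\tau(C)$, and
has dimension at most one otherwise.

We refine each cell by the regular triangulation given by a generic linear
form on $L_c$. For $c=\tau(C)$ we take a form positive on $C$. Where two of
the ten planes meet, the two forms have the same sign, because the cones
share a ray. On each line that occurs as some $L_c$ we fix one sign, using
that of a plane containing the line if there is one. The triangulation
induced on the common face of two cells depends only on the sign on
$L_c\cap L_{c'}$, so the refinements agree and give a triangulation of $A$.
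By Lemma \ref{wedge}(a), the dependencies in the cell
$\mathcal B\setminus\tau(C)$ with negative part in $G(C)$ lie in $C$. So
$G(C)$ is a face.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Let $T$ be any triangulation containing all the $G(C)$. Then
$\Gamma\subseteq X(T)$. Hence $T$ is not regular, and no vector of $\Gamma$ is
extreme in $X(T)$.

Suppose that a flip at $u$ removes $G(C)$. Then $\ngt(u)\subseteq G(C)$, so
$u$ is nonnegative on $\mathcal B(C)$. If $u$ vanishes on $\tau(C)$, then
$u\in C$ by Lemma \ref{wedge}(a), which is impossible as $u$ is extreme. So
$u(x)>0$ for a vertex $x$ of $\tau(C)$. Take $f$ from Lemma \ref{wedge}(b).
It lies in $X(T)$ and is not extreme, so $f\notin\R u$. For small $s>0$ we
have $\ngt(u-sf)\subseteq G(C)$, and hence $u-sf\in X(T)$. Lemma
\ref{change}(c) now gives $f\notin X(T)$, a contradiction.

Thus no sequence of flips joins the triangulation of Lemma \ref{exists} to a
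regular one. The sets $G(C)$ cover $\mathcal B$, so this triangulation is a
complete simplicial fan with thirty rays in $\R^{25}$. The two sides of a
flip, flop or anti-flip are regular refinements of one fan, and so are
joined by bistellar flips by Lemma \ref{refine}. This settles $\rho=5$. For
larger $\rho$ take the product with $(\mathbb P^1)^{\rho-5}$. The new
circuits have constant sign, so the flips of the product fan are those of
the first factor.
\end{proof}

\end{document}
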